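\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Polynomial Growth for the Zakharov System]{Polynomial Growth of Sobolev Norms for the Zakharov System on the Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colliander-Staffilani \cite{CS} showed that the higher Sobolev norms of small solutions to the $2d$ Zakharov system grow at most polynomially in time. We prove that on the cylinder $\mathbb{R}\times\mathbb{T}$ polynomial growth does occur. Arbitrarily close to any smooth datum with mass below that of the ground state, there is a datum whose solution is global, smooth, bounded in the energy space, and satisfies $\|E(t)\|_{H^s}\geq t^{(s-6)/30}$ for every $s>6$ and all large $t$. Moreover, a generic smooth solution is unbounded in every $H^s$ with $s>1$. The growth comes from a ladder of three-wave resonances along which a Langmuir wave absorbs sound waves of bounded frequency. A discrete virial inequality shows that the reaction on the sound waves cannot stop this process.
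\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Following Bourgain \cite{B96,B00}, a central question on Hamiltonian dispersive equations is whether a smooth solution of bounded energy can move part of that energy to ever higher frequencies, so that its higher Sobolev norms are unbounded. The local theory, however sharp, gives only upper bounds for these norms. We consider this question for the Zakharov system \cite{Z}, the basic model of Langmuir turbulence:
\begin{equation}\label{Zak}
\begin{cases}
\ii\partial_tE+\Delta E=nE,\\
\partial_t^2n-\Delta n=\Delta|E|^2.
\end{cases}
\end{equation}
Here $E$ is complex, $n$ is real, and $x=(x_1,y)$ ranges over the cylinder $\cC=\mathbb{R}\times\mathbb{T}$, with $\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$. Putting $\Lambda=(-\Delta)^{1/2}$ and $v=n+\ii\Lambda^{-1}\partial_tn$, we work with the first order form
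\begin{equation}\label{red}
\begin{cases}
\ii\partial_tE+\Delta E=nE,\qquad n=\Re v,\\
\ii\partial_tv-\Lambda v=\Lambda|E|^2,\\
t=0:\ (E,v)=\bu_0=(E_0,v_0).
\end{cases}
\end{equation}
The mass and the energy
\[
\mathcal{M}=\int_{\cC}|E|^2\,dx,\qquad \mathcal{E}=\int_{\cC}\Big(|\nabla E|^2+\frac12|v|^2+n|E|^2\Big)dx
\]
are conserved. We write $\cH^s=H^s(\cC)\times H^{s-1}(\cC)$, so that $\cH^1$ is the energy space, and we give $\cH^\infty=\bigcap_s\cH^s$ its usual Fr\'echet topology.

The Cauchy problem is by now well understood. Well-posedness in the energy space is due to Bourgain-Colliander \cite{BC}. The regularity was lowered to $L^2\times H^{-1/2}$ on $\mathbb{R}^2$ by Bejenaru-Herr-Holmer-Tataru \cite{BHHT}, and almost to this space on $\mathbb{R}^3$ by Bejenaru-Herr \cite{BH}. Hu-Tu-Zhou \cite{HTZ} proposed a physical space approach to these results, and Kishimoto \cite{K} treated tori. For scattering in dimensions three and four we refer to \cite{GN,HPS,CN}, and for finite time blow-up to \cite{GM,Yin,Liu}. On the long time behavior of higher norms, Colliander-Staffilani \cite{CS} proved the bound $\|E(t)\|_{H^s}\lesssim t^{(s-1)+}$ for small solutions on $\mathbb{R}^2$, and Erdo\u{g}an-Tzirakis \cite{ET} proved polynomial bounds on $\mathbb{T}$. We know of no earlier example, on any domain, of a global smooth solution of \eqref{Zak} that is bounded in the energy space and unbounded in a higher norm.

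Lower bounds are also scarce for other equations. For the cubic Schr\"odinger equation on $\mathbb{T}^2$, growth by an arbitrarily large finite factor was obtained by Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} and quantified by Guardia-Kaloshin \cite{GK}. On $\mathbb{R}\times\mathbb{T}^d$, $d\geq2$, Hani-Pausader-Tzvetkov-Visciglia \cite{HPTV} found unbounded orbits, of size $\exp(c\sqrt{\log\log t})$ along a sequence of times. Polynomial or faster growth is known for models with special structure, such as the Szeg\H{o} and Calogero-Moser equations \cite{P,GG,GL}.

Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1(\mathbb{R}^2)$, and let
\[
\cO=\{(E_0,v_0)\in\cH^\infty:\ \|E_0\|_{L^2(\cC)}<\|Q\|_{L^2(\mathbb{R}^2)}\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Consider the system \eqref{red} on $\cC$.
\begin{enumerate}
\item Each $\bu_0\in\cO$ gives rise to a unique solution $(E,v)\in C^\infty([0,\infty);\cH^\infty)$. It is bounded in $\cH^1$, and for each integer $m\geq2$ there are $N_m$ and $C=C(m,\bu_0)$ such that $\|(E,v)(t)\|_{\cH^m}\leq C(1+t)^{N_m}$.
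\item For every $\bu_0\in\cO$ and $\eps>0$ there is $h\in L^2\times L^2$, of norm at most $\eps$ and with Fourier support in $\{|\xi|\leq4\}$, such that $\bu_0+h\in\cO$ and the solution with datum $\bu_0+h$ satisfies
\begin{align}
\lim_{t\to\infty}t^{-\frac{s-6}{30}}\|E(t)\|_{H^s}&=\infty\qquad\text{for every }s>6,\label{poly}\\
\limsup_{t\to\infty}\,(\log t)^{-\frac{s-1}{6}}\|E(t)\|_{H^s}&=\infty\qquad\text{for every }s>1.\label{log}
\end{align}
\item For all data in a dense $G_\delta$ subset of $\cO$, the solution satisfies \eqref{log}, and it satisfies \eqref{poly} with $\limsup$ in place of $\lim$.
\end{enumerate}
\end{theorem}

Part (1) adapts known arguments to the cylinder. It shows that the range $s>1$ in \eqref{log} is sharp, and that \eqref{poly} can be improved only in the value of the exponent. Parts (2) and (3) are new. The case $\bu_0=0$ gives arbitrarily small band-limited data with polynomial growth. These may also be viewed as data on $\mathbb{R}\times\mathbb{T}^{d-1}$, so the same growth occurs in every dimension $d\geq2$.

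\begin{remark}
The theorem does not cover $\mathbb{R}^2$ or $\mathbb{T}^2$, since the proof uses both the compact and the noncompact direction. Our data have finite energy but, unlike those of \cite{HPTV}, they are not spatially localized. The numbers $6$ and $30$ are not optimized, and we do not know whether polynomial growth occurs for $1<s\leq6$.
\end{remark}

The idea of the proof is as follows. A Langmuir wave of frequency $\xi$ can absorb a sound wave of frequency $\eta$ when $|\xi+\eta|^2=|\xi|^2+|\eta|$. On the cylinder there is an infinite chain of such resonances in which every $\eta$ is close to $(0,\pm2)$. After $K$ steps the Langmuir wave has frequency about $\sqrt K$, although only sound waves with $|\eta|\leq3$ were used. Waves of amplitude $a$ complete these steps in time $K/a$. They can be cut off at a length much larger than the distance covered in this time and still have small energy, because the nonlinearity is quadratic.

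The amplitudes along the chain solve a nonlinear lattice system. We show that its first moment is convex up to a negligible boundary term. Hence the transfer goes through even when a fixed fraction of the acoustic energy is consumed, and this is what gives the full range $s>1$.

The approximation of \eqref{red} by three-wave amplitude equations is standard weakly nonlinear geometric optics \cite{KRB,JMR}. Reducing growth to a finite resonant system goes back to \cite{CKSTT}, and Baire's theorem was used to produce unbounded orbits by Hani \cite{H} and G\'erard-Grellier \cite{GG}.

Let $P_{\geq\lambda}$ be the Fourier projection onto $\{|\xi|\geq\lambda\}$. Parts (2) and (3) of Theorem \ref{main} will be deduced from the following proposition.

\begin{proposition}\label{prop}
There are absolute constants $K_*,C_*,c_*>0$ with the following property. Let $K\geq K_*$ be an integer, $0<\beta\leq1/2$, $0<\eps\leq1$, and
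\begin{equation}\label{Tcond}
T\geq C_*\beta^{-1}\eps^{-2}K^{11}\exp(C_*\beta K^{5/2}).
\end{equation}
Then there is $h\in\cO$, with $\|h\|_{L^2\times L^2}\leq\eps$ and Fourier support in $\{|\xi|\leq4\}$, whose solution satisfies
\begin{equation}\label{transfer}
\|P_{\geq\sqrt K/20}E(t)\|_{L^2}>c_*\beta\eps K^{-1/2}\qquad\text{for all }t\in[T/2,T].
\end{equation}
\end{proposition}

With $\beta=1/2$, a fixed fraction of the energy reaches an arbitrarily high frequency. With $\beta=K^{-5/2}$, a polynomially small fraction does so in polynomial time.

\section{Preliminaries}\label{sec:pre}
The notation $A\lesssim B$ means $A\leq CB$. The constant is absolute, except in the proofs of Theorem \ref{global} and Theorem \ref{main}, where it may depend on the datum and on the Sobolev index. We abbreviate $\|\cdot\|_{L^p(\cC)}$ to $\|\cdot\|_p$. Frequencies belong to $\mathbb{R}\times\mathbb{Z}$. For dyadic $\lambda\geq1$, $P_\lambda$ is the Fourier projection onto $\{\lambda\leq\langle\xi\rangle<2\lambda\}$.

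\subsection{Estimates on the cylinder}
We use the Sobolev embeddings of dimension two and the product estimate
\begin{equation}\label{product}
\|fg\|_{H^s}\lesssim\|f\|_{H^{s_1}}\|g\|_{H^{s_2}},\qquad 0\leq s\leq\min(s_1,s_2),\quad s<s_1+s_2-1.
\end{equation}
Takaoka-Tzvetkov \cite{TT} proved that
\begin{equation}\label{strichartz}
\|\e^{\ii t\Delta}f\|_{L^4([0,1]\times\cC)}\lesssim\|f\|_2.
\end{equation}
Weinstein's inequality \cite{W} on $\mathbb{R}^2$ reads $\|f\|_{L^4}^2\leq\sqrt2\,\|Q\|_{L^2}^{-1}\|f\|_{L^2}\|\nabla f\|_{L^2}$. Take smooth real $\phi_1(y),\phi_2(y)$, each vanishing on an arc, with $\phi_1^2+\phi_2^2=1$. Apply the inequality to $\phi_1f$ and $\phi_2f$, and use $\|f\|_4^2\leq\sum_i\|\phi_if\|_4^2$ and Cauchy-Schwarz. This gives, on $\cC$,
\begin{equation}\label{GN}
\|f\|_4^2\leq\sqrt2\,\|Q\|_{L^2}^{-1}\|f\|_2\big(\|\nabla f\|_2^2+C\|f\|_2^2\big)^{1/2}.
\end{equation}

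Finally, let $\Theta=\zeta\cdot x-\omega t$ with $\zeta\in\mathbb{R}\times\mathbb{Z}$, and let $F=F(t,x_1)$. Then
\begin{gather}
(\ii\partial_t+\Delta)(F\e^{\ii\Theta})=\big((\omega-|\zeta|^2)F+\ii\partial_tF+2\ii\zeta_1\partial_{x_1}F+\partial_{x_1}^2F\big)\e^{\ii\Theta},\label{modS}\\
\|(\Lambda-|\zeta|)(F\e^{\ii\Theta})\|_2\leq\|\partial_{x_1}F\|_2.\label{modW}
\end{gather}
The second formula holds because $\xi\mapsto|\xi|$ is $1$-Lipschitz.

\subsection{The resonant ladder}
Given $p_0<p_1<\dots<p_K$, we put, for $0\leq k\leq K$ and $0\leq j<K$,
\[
\xi_k=(p_k,(-1)^k),\qquad d_j=p_{j+1}-p_j,\qquad \eta_j=\xi_{j+1}-\xi_j,\qquad g_j=|\eta_j|=(d_j^2+4)^{1/2}.
\]
The mismatches of the quadratic interactions among these modes are
\[
D^\pm_{jk}=|\xi_k|^2\pm|\eta_j|-|\xi_k\pm\eta_j|^2,\qquad D^0_{lk}=|\xi_k|^2-|\xi_l|^2-|\xi_k-\xi_l|\quad(0\leq l\leq K).
\]

\begin{lemma}\label{ladder}
For every $K\geq2$ one can choose $p_0\in[2,3]$ and $p_1,\dots,p_K$ so that:
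\begin{enumerate}
\item $|\xi_{j+1}|^2-|\xi_j|^2=g_j$, the sequence $g_j\in[2,3]$ is decreasing, and $2k\leq p_k^2\leq9+3k$;
\item $p_K^{-1}\leq d_j\leq1$ and $d_j-d_{j+1}\geq p_K^{-3}$;
\item $|D^+_{jk}|\gtrsim K^{-3}$ if $k\neq j$, $\ |D^-_{jk}|\gtrsim K^{-3}$ if $k\neq j+1$, and $|D^0_{lk}|\geq2$ if $k\neq l,l+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The resonance condition is $d_j(2p_j+d_j)=(d_j^2+4)^{1/2}$, that is,
\[
d_j=2(\Sigma_j^2-1)^{-1/2},\qquad \Sigma_j=2p_j+d_j=p_j+p_{j+1}.
\]
For $p_j\geq2$ it has a unique solution $d_j\in(0,1)$, which is smooth in $p_j$. So any $p_0\in[2,3]$ determines the ladder. As $\Sigma_j$ increases with $j$, both $d_j$ and $g_j$ decrease, and (1) follows. Next, $d_j=g_j/\Sigma_j\geq p_K^{-1}$. Hence $\Sigma_{j+1}-\Sigma_j\geq2p_K^{-1}$. The derivative of $2(\Sigma^2-1)^{-1/2}$ is at most $-2\Sigma^{-2}\leq-\frac12p_K^{-2}$, and (2) follows.

If $k<l$, then $D^0_{lk}\leq-2$. If $k\geq l+2$, the triangle inequality gives
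\[
D^0_{lk}=\sum_{j=l}^{k-1}|\eta_j|-\Big|\sum_{j=l}^{k-1}\eta_j\Big|\geq g_l+g_{l+1}-|\eta_l+\eta_{l+1}|\geq4-d_l-d_{l+1}\geq2.
\]
From $g_j=2p_jd_j+d_j^2=2p_{j+1}d_j-d_j^2$ we compute
\[
\begin{array}{lll}
D^+_{jk}=2(p_j-p_k)d_j, & D^-_{jk}=2(p_k-p_{j+1})d_j-8, & \text{if } k-j\text{ is even},\\[2pt]
D^+_{jk}=2(p_j-p_k)d_j-8,\quad & D^-_{jk}=2(p_k-p_{j+1})d_j,\quad & \text{if } k-j\text{ is odd}.
\end{array}
\]
By (2), each of the products $(p_j-p_k)d_j$ and $(p_k-p_{j+1})d_j$ is either zero or at least $p_K^{-2}$ in size. Also $2p_jd_j\leq3$. It therefore remains to keep
\[
F_{jk}=(p_k-p_{j+1})d_j,\qquad k\geq j+2,
\]
away from $4$. We do this by the choice of $p_0$.

Let a prime denote the derivative in $p_0$. Differentiating $p_{j+1}^2-p_j^2=g_j$ gives
\[
(p_{j+1}-e_j)p_{j+1}'=(p_j-e_j)p_j',\qquad e_j=\frac{d_j}{2g_j}\in(0,1).
\]
Thus $(p_j-1)/(p_{j+1}-1)\leq p_{j+1}'/p_j'<1$. So $p_j'$ decreases with $j$, and $p_j'\geq(p_0-1)/(p_j-1)\geq p_K^{-1}$. Consequently $(p_k-p_{j+1})'<0$, and
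\[
(\log F_{jk})'\leq\frac{d_j'}{d_j}=-\frac{p_j'}{p_{j+1}-e_j}\leq-\frac1{9+3K}.
\]
For $0<\delta\leq1$, the set of $p_0\in[2,3]$ with $|F_{jk}-4|\leq\delta$ thus has measure at most $(9+3K)\delta$. There are fewer than $K^2$ pairs $(j,k)$. For $\delta=K^{-3}/20$ these sets do not cover $[2,3]$, and we take $p_0$ outside their union.
\end{proof}

\section{Stability and Polynomial Upper Bounds}\label{sec:energy}
The first lemma compares a solution with an approximate solution by means of the relative energy. The free weight $\kappa$ will keep the Gronwall factor bounded when the Langmuir wave is small.

\begin{lemma}[Stability]\label{stab}
There is an absolute constant $C_1$ such that the following holds. Let $(E,v)$ and $(\wt E,\wt v)$ belong to $C^1([0,T];\cH^\infty)$. Suppose that $(E,v)$ solves \eqref{red}, and put $\wt n=\Re\wt v$,
\[
R_1=(\ii\partial_t+\Delta)\wt E-\wt n\wt E,\qquad R_2=(\ii\partial_t-\Lambda)\wt v-\Lambda|\wt E|^2.
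\]
Let $\kappa\geq1$ satisfy $\|\wt n\|_\infty+\|\wt E\|_\infty^2\leq\kappa/100$ on $[0,T]$, and put
\begin{align*}
\Gamma&=\int_0^T\big(\kappa^{-1}\|\partial_t\wt n\|_\infty+\kappa^{-1/2}\|\partial_t\wt E\|_\infty+\kappa^{1/2}\|\wt E\|_\infty\big)dt,\\
\delta&=\|(E-\wt E,v-\wt v)(0)\|_{\cH^1}+\int_0^T\big(\|R_1\|_{H^1}+\|R_2\|_2\big)dt.
\end{align*}
If $\delta_1:=C_1\kappa^{1/2}\e^{C_1\Gamma}\delta\leq C_1^{-1}$, then $\|(E-\wt E,v-\wt v)\|_{\cH^1}\leq\delta_1$ on $[0,T]$.
\end{lemma}
\begin{proof}
Put $w=E-\wt E$, $z=v-\wt v$, $\sigma=\Re z$ and $\rho=2\Re(\overline{\wt E}w)+|w|^2$. Then
\[
\ii\partial_tw=\mathcal{A}-R_1,\qquad \ii\partial_tz=\Lambda\mathcal{B}-R_2,
\]
where $\mathcal{A}=-\Delta w+\wt nw+\sigma\wt E+\sigma w$ and $\mathcal{B}=z+\rho$. Define
\begin{align*}
\mathcal{N}&=\int\Big(|\nabla w|^2+\frac12|z|^2+\wt n|w|^2+\sigma\rho+\kappa|w|^2\Big)dx,\\
\mathcal{N}_0&=\|\nabla w\|_2^2+\|z\|_2^2+\kappa\|w\|_2^2.
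\end{align*}
We have
\[
\Big|\int\wt n|w|^2\Big|\leq\frac{\mathcal{N}_0}{100},\qquad 2\int|\sigma\wt Ew|\leq\frac{\mathcal{N}_0}{10},\qquad\int|\sigma||w|^2\lesssim\mathcal{N}_0^{3/2}.
\]
So, as long as $\mathcal{N}_0$ is below a small absolute constant, $\mathcal{N}_0/4\leq\mathcal{N}\leq2\mathcal{N}_0$. In the same regime $\|\mathcal{A}\|_{H^{-1}}\lesssim\kappa^{1/2}\mathcal{N}^{1/2}$ and $\|\mathcal{B}\|_2\lesssim\mathcal{N}^{1/2}$. Differentiating,
\begin{align*}
\frac{d\mathcal{N}}{dt}={}&2\Re\int\overline{\partial_tw}\,\mathcal{A}+\Re\int\overline{\partial_tz}\,\mathcal{B}+\int\partial_t\wt n\,|w|^2\\
&+2\int\sigma\Re(\overline{\partial_t\wt E}\,w)+2\kappa\Im\int(\sigma\wt E-R_1)\overline w.
\end{align*}
In the first two integrals only $R_1$ and $R_2$ contribute, because $\int|\mathcal{A}|^2$ and $\int\overline{\Lambda\mathcal{B}}\,\mathcal{B}$ are real. If $G(t)$ denotes the integrand in $\Gamma$, we obtain
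\[
\frac{d\mathcal{N}}{dt}\lesssim G(t)\mathcal{N}+\kappa^{1/2}\big(\|R_1\|_{H^1}+\|R_2\|_2\big)\mathcal{N}^{1/2}.
\]
Gronwall's inequality gives $\mathcal{N}_0^{1/2}\lesssim\kappa^{1/2}\e^{C\Gamma}\delta$. If $C_1$ is large, the smallness of $\mathcal{N}_0$ persists on $[0,T]$ by continuity.
\end{proof}

To prove part (1) of Theorem \ref{main}, we use the time derivative of $E$ as in Ozawa-Tsutsumi \cite{OT}, together with Strichartz estimates on short intervals as in \cite{BGT,PTV}.

\begin{theorem}[Global existence and upper bounds]\label{global}
Part (1) of Theorem \ref{main} holds.
\end{theorem}
\begin{proof}
Uniqueness is the case $\delta=0$ of Lemma \ref{stab}. For existence, let $J$ be the Fourier projection onto $\{|\xi|\leq N\}$ and consider
\[
\ii\partial_tE+\Delta E=J(nE),\qquad\ii\partial_tv-\Lambda v=\Lambda J|E|^2,\qquad(E,v)(0)=J\bu_0.
\]
This is an ordinary differential equation in $JL^2\times JL^2$, and it conserves $\mathcal{M}$ and $\mathcal{E}$. With $\theta=\|E_0\|_2/\|Q\|_{L^2}<1$, inequality \eqref{GN} gives
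\[
\mathcal{E}\geq(1-\theta)\Big(\|\nabla E\|_2^2+\frac12\|v\|_2^2\Big)-C\mathcal{M}.
\]
So the solution is global and bounded in $\cH^1$, uniformly in $N$.

We prove polynomial bounds, uniform in $N$, by induction on $m\geq2$. Fix $T$ and put
\[
B=1+\sup_{[0,T]}\|(E,v)\|_{\cH^{m-1}},\qquad Z=1+\sup_{[0,T]}\|(E,v)\|_{\cH^m}.
\]
Interpolation and \eqref{product} give, on $[0,T]$,
\begin{equation}\label{interp}
\|E\|_{H^{m-2/3}}+\|v\|_{H^{m-5/3}}\lesssim BZ^{1/3},\qquad\|nE\|_{H^{m-17/10}}\lesssim B^2Z^{1/3}.
\end{equation}
Let $I\subset[0,T]$ have length at most one. Split it into $\lambda$ intervals of length at most $\lambda^{-1}$, and apply \eqref{strichartz} and Duhamel's formula on each. Then
\begin{align*}
\|P_\lambda E\|_{L^4(I;W^{m-1,4})}&\lesssim\lambda^{m-3/4}\sup_I\big(\|P_\lambda E\|_2+\lambda^{-1}\|P_\lambda(nE)\|_2\big)\\
&\lesssim\lambda^{-1/20}B^2Z^{1/3}.
\end{align*}
Summing over $\lambda$,
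\begin{equation}\label{L4}
\|E\|_{L^4(I;W^{m-1,4})}\lesssim B^2Z^{1/3}.
\end{equation}

For $|\alpha|=m-2$ let $\mathcal{E}_\alpha=\|\partial^\alpha E_t\|_2^2+\frac12\|\nabla\partial^\alpha v\|_2^2$. Since $n_t=\Lambda\Im v$,
\[
\frac{d\mathcal{E}_\alpha}{dt}=2\Im\int\partial^\alpha(n_tE+nE_t)\,\overline{\partial^\alpha E_t}+\int\partial^\alpha n_t\,\partial^\alpha\Delta|E|^2.
\]
The term containing $n|\partial^\alpha E_t|^2$ vanishes. As $\Delta E=J(nE)-\ii E_t$, the other two terms of top order combine:
\[
2\int\partial^\alpha n_t\Big(\Im\big(E\,\overline{\partial^\alpha E_t}\big)+\Re\big(\overline E\,\partial^\alpha\Delta E\big)\Big)=2\int\partial^\alpha n_t\,\Re\big(\overline E\,\partial^\alpha J(nE)\big).
\]
Thus every remaining term pairs $\partial^\alpha E_t$ or $\partial^\alpha n_t$, whose $L^2$ norms are $O(B^2Z)$, with a function whose $L^2$ norm is bounded by one of
\[
\|E\|_\infty\|nE\|_{H^{m-2}},\qquad\|E\|_{W^{m-1,4}}^2,
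\]
or, when $m\geq3$, by one of
\[
\|n_t\|_{W^{m-3,4}}\|E\|_{W^{m-2,4}},\qquad\|n\|_{W^{m-2,4}}\|E_t\|_{W^{m-3,4}}.
\]
For the last two we use
\begin{gather*}
\|n_t\|_{W^{m-3,4}}+\|n\|_{W^{m-2,4}}\lesssim\|v\|_{H^{m-3/2}}\leq(BZ)^{1/2},\\
\|E_t\|_{W^{m-3,4}}\lesssim\|E\|_{W^{m-1,4}}+\|nE\|_{H^{m-2}}.
\end{gather*}
By \eqref{interp} and \eqref{L4}, all four quantities are $O(B^4Z^{5/6})$ in $L^1(I)$. Hence
\[
\mathcal{E}_\alpha(t)\lesssim1+(1+T)B^6Z^{11/6}\qquad\text{on }[0,T].
\]
The equation for $E$ and \eqref{interp} give $\|(E,v)\|_{\cH^m}^2\lesssim\sum_\alpha\mathcal{E}_\alpha+B^4Z^{2/3}$. Therefore $Z\lesssim(1+T)^6B^{36}$, which closes the induction.

The approximations are thus bounded in $C^1([0,T];\cH^m)$ for all $m$ and $T$. By the theorems of Arzel\`a-Ascoli and Rellich, a subsequence converges as $N\to\infty$, weakly in $\cH^m$ at each time and strongly on compact sets of $[0,\infty)\times\cC$. The limit solves \eqref{red} and obeys the same bounds. It is smooth in time by the equation.
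\end{proof}

We write $E[\bu](t)$ for the first component of the solution with datum $\bu\in\cO$, and $S_Rf(x_1,y)=f(x_1-R,y)$.

\begin{corollary}\label{super}
Fix $T>0$ and $\lambda>0$.
\begin{enumerate}
\item The map $\bu\mapsto E[\bu]$ is continuous from $\cO$ to $C([0,T];L^2)$.
\item Let $\bu_1,\bu_2\in\cO$, and suppose that $\bu_1+S_R\bu_2\in\cO$ for all large $R$. Then, uniformly for $t\in[0,T]$,
\[
\lim_{R\to\infty}\|P_{\geq\lambda}E[\bu_1+S_R\bu_2](t)\|_2^2=\|P_{\geq\lambda}E[\bu_1](t)\|_2^2+\|P_{\geq\lambda}E[\bu_2](t)\|_2^2.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is Lemma \ref{stab} with $R_1=R_2=0$.

For (2), let $(E_i,v_i)$ be the solution with datum $\bu_i$, and apply Lemma \ref{stab} with $(\wt E,\wt v)=(E_1+S_RE_2,v_1+S_Rv_2)$. The quantities $\kappa$ and $\Gamma$ can be bounded independently of $R$. The errors are
\[
R_1=-n_1S_RE_2-E_1S_Rn_2,\qquad R_2=-2\Lambda\Re\big(\overline{E_1}S_RE_2\big).
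\]
Both trajectories over $[0,T]$ are compact in the algebra $H^2$, in which compactly supported functions are dense. Hence $\delta\to0$ as $R\to\infty$, and $E[\bu_1+S_R\bu_2]-\wt E\to0$ in $C([0,T];L^2)$. By compactness again, the inner product of $P_{\geq\lambda}E_1(t)$ and $S_RP_{\geq\lambda}E_2(t)$ tends to zero uniformly in $t$.
\end{proof}

\section{Virial Inequality and Transport along the Ladder}\label{sec:virial}
Fix the ladder of Lemma \ref{ladder} and $0<\beta\leq1/2$. Put $\gamma_j=\beta^2g_j/2$, so that $\frac12>\gamma_0\geq\gamma_1\geq\dots>0$. The resonant interactions lead to the following system for real functions $u_0,\dots,u_K$ and $\nu_0,\dots,\nu_{K-1}$ of a slow time $\tau$:
\begin{equation}\label{ode}
\begin{cases}
\dot u_k=\nu_{k-1}u_{k-1}-\nu_ku_{k+1},\\
\dot\nu_j=-\gamma_ju_ju_{j+1},\\
\tau=0:\ u_0=1,\quad u_k=0\ \ (k\geq1),\quad\nu_j=1\ \ (0\leq j<K).
\end{cases}
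\end{equation}
By convention $\nu_{-1}=\nu_K=0$.

\begin{lemma}[Transport]\label{virial}
The solution of \eqref{ode} is global, with $\sum_ku_k^2=1$ and $|\nu_j|\leq1$. If $K$ exceeds an absolute constant, then
\[
\sum_{k\geq K/400}u_k(\tau)^2\geq\frac1{400}\qquad\text{for }\ \frac K{16}\leq\tau\leq\frac K4.
\]
\end{lemma}
\begin{proof}
Put $Y_j=\sum_{k>j}u_k^2$. The first equation gives $\sum_ku_k^2=1$ and $\dot Y_j=2\nu_ju_ju_{j+1}$. The second then gives the Manley-Rowe relations
\begin{equation}\label{MR}
\nu_j^2=1-\gamma_jY_j.
\end{equation}
This proves the first assertion.

Consider the first moment $X=\sum_kku_k^2=\sum_{j}Y_j$. We have $\dot X=2\sum_j\nu_ju_ju_{j+1}$. When we differentiate again, the terms $\nu_j\nu_{j+1}u_ju_{j+2}$ cancel in pairs, and
\[
\frac12\ddot X=\sum_{k=0}^K(\nu_k^2-\nu_{k-1}^2)u_k^2-\sum_{j=0}^{K-1}\gamma_ju_j^2u_{j+1}^2.
\]
By \eqref{MR} and the monotonicity of $\gamma_j$,
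\[
\nu_k^2-\nu_{k-1}^2=\gamma_{k-1}Y_{k-1}-\gamma_kY_k\geq\gamma_{k-1}u_k^2\qquad(1\leq k<K).
\]
At the two ends, $\nu_0^2=1-\gamma_0+\gamma_0u_0^2$ and $-\nu_{K-1}^2=-1+\gamma_{K-1}u_K^2$. On the other hand,
\[
\sum_{j=0}^{K-1}\gamma_ju_j^2u_{j+1}^2\leq\frac12\sum_{j=0}^{K-1}\gamma_j(u_j^4+u_{j+1}^4)\leq\gamma_0u_0^4+\sum_{k=1}^K\gamma_{k-1}u_k^4.
\]
The quartic terms therefore have a favorable sign, and
\begin{equation}\label{convex}
\ddot X\geq2(1-\gamma_0)u_0^2-2u_K^2\geq u_0^2-2u_K^2.
\end{equation}

To control $u_K$, let $W=\sum_k\e^ku_k^2$. Then
\[
\dot W=2(\e-1)\sum_j\e^j\nu_ju_ju_{j+1}\leq2(\e-1)\e^{-1/2}W\leq3W.
\]
Hence $u_K^2\leq\e^{3\tau-K}\leq\e^{-K/4}$ for $0\leq\tau\leq K/4$. Since $|\dot u_0|\leq1$, we also have $u_0\geq1/2$ on $[0,1/2]$. As $\dot X(0)=0$, it follows from \eqref{convex} that, for large $K$,
\[
\dot X(\tau)\geq\frac18-\frac K2\e^{-K/4}\geq\frac1{10}\qquad\text{on }[1/2,K/4].
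\]
Since $X\geq0$, this yields $X\geq K/200$ on $[K/16,K/4]$. We conclude by noting that $X\leq K/400+K\sum_{k\geq K/400}u_k^2$.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{sec:prop}
Throughout this section $K$ is large. Implicit constants do not depend on $K,\beta,\eps,T$ or on the choice of $C_*\geq1$.

\subsection{The approximate solution}
Fix a Schwartz function $\chi$ on $\mathbb{R}$ with $0\leq\chi\leq1=\chi(0)$ and $\operatorname{supp}\widehat\chi\subset[-1,1]$. With a small absolute constant $c_1$ chosen below, put
\[
a=\frac K{4T},\qquad L=\frac{c_1\eps^2}{Ka^2},\qquad\varrho=\frac KL,\qquad A(x_1)=a\chi(x_1/L).
\]
By \eqref{Tcond},
\begin{equation}\label{param}
a\leq\beta\eps^2K^{-10}\e^{-C_*\beta K^{5/2}},\qquad aL^{1/2}\sim\eps K^{-1/2},\qquad\varrho\sim\eps^{-2}K^2a^2,\qquad\varrho\leq a.
\end{equation}
Introduce the phases
\[
\theta_k=\xi_k\cdot x-|\xi_k|^2t,\qquad\varphi_j=\eta_j\cdot x-|\eta_j|t.
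\]
They satisfy $\theta_{j+1}=\theta_j+\varphi_j$ by Lemma \ref{ladder}(1). Introduce also the amplitudes
\[
U_k(t,x_1)=\beta A\,u_k(At),\qquad V_j(t,x_1)=2\ii A\,\nu_j(At).
\]
By \eqref{ode}, with terms outside the range of indices omitted,
\begin{equation}\label{amp}
\ii\partial_tU_k=\frac12\big(V_{k-1}U_{k-1}+\overline{V_k}U_{k+1}\big),\qquad\ii\partial_tV_j=|\eta_j|U_jU_{j+1}.
\end{equation}
We set $\wt E=E^{(1)}+E^{(2)}$ and $\wt v=v^{(1)}+v^{(2)}$, where
\begin{gather*}
E^{(1)}=\sum_kU_k\e^{\ii\theta_k},\qquad v^{(1)}=\sum_jV_j\e^{\ii\varphi_j},\\
E^{(2)}=\sum_{k\neq j}\frac{V_jU_k}{2D^+_{jk}}\e^{\ii(\theta_k+\varphi_j)}+\sum_{k\neq j+1}\frac{\overline{V_j}U_k}{2D^-_{jk}}\e^{\ii(\theta_k-\varphi_j)},\\
v^{(2)}=\sum_{k\neq l,l+1}\frac{|\xi_k-\xi_l|U_kU_l}{D^0_{lk}}\e^{\ii(\theta_k-\theta_l)}.
\end{gather*}

The datum is
\[
h=(E^{(1)},v^{(1)})\big|_{t=0}=\Big(\beta A\e^{\ii\xi_0\cdot x},\ 2\ii A\sum_j\e^{\ii\eta_j\cdot x}\Big).
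\]
Its Fourier support lies in $\{|\xi|\leq4\}$. Since $L^{-1}\leq K^{-10}$, Lemma \ref{ladder}(2) shows that the functions $A\e^{\ii\eta_j\cdot x}$ have disjoint Fourier supports. Hence
\[
\|h\|_{L^2\times L^2}^2=(\beta^2+4K)\|A\|_2^2\leq\eps^2
\]
if $c_1$ is small enough. The mass of $h$ is $O(K^{-1})$, so $h\in\cO$. Let $(E,v)$ be the solution with datum $h$.

\subsection{The error terms}
Put $\|F\|_*=\sup_{[0,T]\times\cC}\langle x_1/L\rangle|F|$, so that $\|F\|_\infty\leq\|F\|_*$ and $\|F\|_2\lesssim L^{1/2}\|F\|_*$. By \eqref{ode} and Lemma \ref{virial}, the derivatives of $u_k$ and $\nu_j$ of order at most four are bounded by an absolute constant. Since $at\leq K/4$, each amplitude $F=U_k$ or $V_j$ satisfies
\begin{equation}\label{symb}
\|\partial_{x_1}^iF\|_*\lesssim a\varrho^i,\qquad\|\partial_t\partial_{x_1}^iF\|_*\lesssim a^2\varrho^i\qquad(0\leq i\leq3).
\end{equation}
The sums $E^{(1)},v^{(1)}$ have $O(K)$ terms with coefficients $O(a)$. By Lemma \ref{ladder}(3), the sums $E^{(2)},v^{(2)}$ have $O(K^2)$ terms with coefficients $O(K^3a^2)$. Therefore
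\begin{equation}\label{sizes}
\|E^{(1)}\|_*+\|v^{(1)}\|_*\lesssim Ka,\qquad\|E^{(2)}\|_*+\|v^{(2)}\|_*\lesssim K^5a^2.
\end{equation}
All phases have spatial frequency $O(K^{1/2})$ and time frequency $O(K)$. So a spatial derivative costs at most a factor $K^{1/2}$ in these bounds, and a time derivative at most a factor $K$.

We compute the errors $R_1,R_2$ of Lemma \ref{stab} from \eqref{modS} and \eqref{modW}. The resonant terms of $(\Re v^{(1)})E^{(1)}$ and $\Lambda|E^{(1)}|^2$ are cancelled by \eqref{amp}. The nonresonant ones are cancelled by $E^{(2)}$ and $v^{(2)}$. The diagonal terms $U_k^2$ of $|E^{(1)}|^2$ fall under \eqref{modW} with $\zeta=0$. Say that a function has \emph{size} $S$ if its $L^2$ norm is $O(SL^{1/2})$ on $[0,T]$. By \eqref{param}, \eqref{symb} and \eqref{sizes}, what remains is:
\begin{enumerate}
\item terms with an $x_1$-derivative of a coefficient of $E^{(1)}$ or $v^{(1)}$, of total size $K^{3/2}a\varrho\sim\eps^{-2}K^{7/2}a^3$;
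\item terms with a $t$- or $x_1$-derivative of a coefficient of $E^{(2)}$ or $v^{(2)}$, or with an $x_1$-derivative of a coefficient of $|E^{(1)}|^2$, of total size $K^{11/2}a^3$;
\item the function $\wt n\wt E-(\Re v^{(1)})E^{(1)}$, of size $K^6a^3$, and the function $\Lambda(|\wt E|^2-|E^{(1)}|^2)$, of size $K^{13/2}a^3$.
\end{enumerate}
Allowing for one more derivative in $R_1$, we get
\[
\|R_1\|_{H^1}+\|R_2\|_2\lesssim\eps^{-2}K^{13/2}a^3L^{1/2}\lesssim\eps^{-1}K^6a^2.
\]
The initial difference is $-(E^{(2)},v^{(2)})(0)$, whose $\cH^1$ norm is $O(K^5a)$. Since $T=K/(4a)$, the quantity $\delta$ of Lemma \ref{stab} satisfies
\begin{equation}\label{delta}
\delta\lesssim\eps^{-1}K^7a.
\end{equation}

Next, $\sum_k|u_k|\leq(K+1)^{1/2}$, $|\eta_j|\leq3$, and $K^6a\leq\beta$. Hence
\[
\|\wt E\|_\infty\lesssim\beta K^{1/2}a,\qquad\|\partial_t\wt E\|_\infty\lesssim\beta K^{3/2}a,\qquad\|\wt n\|_\infty+\|\partial_t\wt n\|_\infty\lesssim Ka.
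\]
We take $\kappa=K^2$. Then
\[
\Gamma\lesssim\frac Ka\big(K^{-1}a+\beta K^{1/2}a+\beta K^{3/2}a\big)\lesssim1+\beta K^{5/2}.
\]
Now fix $C_*$ so large that $C_1\Gamma\leq C+C_*\beta K^{5/2}$. By \eqref{param} and \eqref{delta},
\[
\delta_1\lesssim\eps^{-1}K^8a\,\e^{C_*\beta K^{5/2}}\leq\beta\eps K^{-2}.
\]
So Lemma \ref{stab} applies for large $K$. Together with \eqref{sizes} it gives
\begin{equation}\label{close}
\sup_{[0,T]}\|E-E^{(1)}\|_2\lesssim\beta\eps K^{-2}.
\end{equation}

\subsection{The lower bound}
Let $\Pi_k$ be the Fourier projection onto the frequencies whose first coordinate is at distance less than $(2p_K)^{-1}$ from $p_k$. By Lemma \ref{ladder}(2) these sets are disjoint. Plancherel's theorem gives
\[
\|\Pi_kE^{(1)}-U_k\e^{\ii\theta_k}\|_2\leq2p_K\sum_l\|\partial_{x_1}U_l\|_2\lesssim K^{3/2}a\varrho L^{1/2}\lesssim\beta\eps K^{-9}.
\]
For $k\geq K/400$ we have $p_k^2\geq K/200$, so the range of $\Pi_k$ lies in that of $P_{\geq\sqrt K/20}$. Therefore
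\[
\|P_{\geq\sqrt K/20}E^{(1)}(t)\|_2\geq\Big(\sum_{k\geq K/400}\|U_k(t)\|_2^2\Big)^{1/2}-C\beta\eps K^{-8}.
\]
If $t\in[T/2,T]$ and $\chi(x_1/L)\geq1/2$, then $A(x_1)t\in[K/16,K/4]$. The set of such $x_1$ has measure comparable to $L$, so Lemma \ref{virial} gives
\[
\sum_{k\geq K/400}\|U_k(t)\|_2^2\gtrsim\beta^2a^2L\sim\beta^2\eps^2K^{-1}.
\]
Combining this with \eqref{close}, we obtain \eqref{transfer} for $K\geq K_*$. \qed

\section{Proof of Theorem \ref{main}}\label{sec:thm}
Part (1) is Theorem \ref{global}.

\subsection{Two sequences of building blocks}
For each large integer $i$ we apply Proposition \ref{prop} twice, both times with $\eps=i^{-2}$.

First take $T=2^i$, $K=K_i:=\lfloor2^{i/14}\rfloor$ and $\beta=K_i^{-5/2}$. Condition \eqref{Tcond} reads $2^i\geq C_*\e^{C_*}i^4K_i^{27/2}$, which holds for large $i$. We obtain a datum $h_i$ whose solution satisfies
\begin{equation}\tag{$A_i$}
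\|P_{\geq\sqrt{K_i}/20}E(t)\|_2>c_*i^{-2}K_i^{-3}\qquad\text{for all }t\in[2^{i-1},2^i].
\end{equation}
Next take $K=2^i$, $\beta=1/2$ and $T=T_i:=\exp(C_*2^{5i/2})$. Again \eqref{Tcond} holds for large $i$. We obtain a datum $h_i'$ whose solution satisfies
\begin{equation}\tag{$B_i$}
\|P_{\geq2^{i/2}/20}E(T_i)\|_2>\frac{c_*}2\,i^{-2}2^{-i/2}.
\end{equation}
Both data have norm at most $i^{-2}$ in $L^2\times L^2$ and Fourier support in $\{|\xi|\leq4\}$.

Property $(A_i)$ implies
\[
\|E(t)\|_{H^s}\gtrsim i^{-2}K_i^{(s-6)/2}\gtrsim(\log t)^{-2}\,t^{(s-6)/28}\qquad(s>6,\ 2^{i-1}\leq t\leq2^i).
\]
Property $(B_i)$ implies
\[
\|E(T_i)\|_{H^s}\gtrsim i^{-2}2^{i(s-1)/2}\gtrsim(\log\log T_i)^{-2}(\log T_i)^{(s-1)/5}\qquad(s>1).
\]
Thus \eqref{poly} follows if $(A_i)$ holds for all large $i$, and its $\limsup$ version follows if $(A_i)$ holds for infinitely many $i$. Likewise \eqref{log} follows if $(B_i)$ holds for infinitely many $i$. Non-strict inequalities in $(A_i)$ and $(B_i)$ suffice for these conclusions.

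\subsection{Growth at all large times}
Let $\bu_0\in\cO$ and $\eps>0$. Choose $i_0$ so large that the blocks exist for $i\geq i_0$, and that
\[
2\sum_{i\geq i_0}i^{-2}<\min\big(\eps,\ \|Q\|_{L^2}-\|E_0\|_2\big).
\]
List the blocks $h_i,h_i'$ with $i\geq i_0$ as $f_1,f_2,\dots$. We choose $R_1,R_2,\dots\in\mathbb{R}$ inductively so that the solution with datum
\[
\bu_l=\bu_0+S_{R_1}f_1+\dots+S_{R_l}f_l
\]
has the properties attached to each of $f_1,\dots,f_l$. By the triangle inequality, $\bu_l\in\cO$ for any choice of translations. Each property is a strict inequality for a continuous function on a compact set of times. So, once $\bu_{l-1}$ is constructed, Corollary \ref{super}(2) shows that every sufficiently large $R_l$ works.

The series $h=\sum_lS_{R_l}f_l$ converges in $L^2\times L^2$, and its sum has norm at most $\eps$. All its terms have Fourier support in $\{|\xi|\leq4\}$, so it also converges in $\cH^\infty$. Moreover $\bu_0+h\in\cO$. By Corollary \ref{super}(1), the solution with datum $\bu_0+h$ satisfies the non-strict forms of $(A_i)$ and $(B_i)$ for all $i\geq i_0$. This proves part (2).

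\subsection{Genericity}
For large $l$, let $\mathcal{U}_l$ be the set of data in $\cO$ whose solution satisfies both $(A_i)$ and $(B_i)$ for some $i\geq l$. It is open by Corollary \ref{super}(1).

Given $\bu_0\in\cO$ and a large $i\geq l$, two applications of Corollary \ref{super}(2) give $R$ and $R'$ such that $\bu_0+S_Rh_i+S_{R'}h_i'\in\mathcal{U}_l$. These data tend to $\bu_0$ in $\cH^\infty$ as $i\to\infty$, so $\mathcal{U}_l$ is dense.

Since $\cO$ is an open subset of a Fr\'echet space, Baire's theorem shows that $\bigcap_l\mathcal{U}_l$ is a dense $G_\delta$ subset of $\cO$. Each of its elements satisfies $(A_i)$ and $(B_i)$ for infinitely many $i$. This proves part (3). \qed

\end{document}
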